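\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{THEOREM}[section]
\newtheorem{cor}[thm]{COROLLARY}
\newtheorem{defn}[thm]{DEFINITION}
\newtheorem{lemma}[thm]{LEMMA}
\newtheorem{prop}[thm]{PROPOSITION}

\newcommand{\F}{{\mathcal F}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\mR}{{\mathbb R}}
\newcommand{\mZ}{{\mathbb Z}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\e}{{\epsilon}}
\newcommand{\sm}{\smallsetminus}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title{Existence of compact foliations in high codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every $k$-plane field on a closed manifold of dimension
$n\geq 300\,rk^2$ is homotopic to a $C^r$-foliation whose leaves are all tori.
Here $r$ is any positive integer, and nothing is assumed about the topology of
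the manifold. Thus in high codimension the existence of a compact foliation is
a question of homotopy theory alone, in contrast with the existence of a
compact Hausdorff foliation. As applications, we determine for all large $n$
the dimensions $k\leq n/2$ of the compact $C^r$-foliations of the $n$-sphere,
we foliate aspherical manifolds of non-zero Euler characteristic by tori, and
we show that any closed manifold, such as the $2$-sphere, can degenerate to
tori within a compact foliation.
\end{abstract}

\thanks{2020 {\it Mathematics Subject Classification}. Primary: 57R30;
Secondary: 57R25, 37D30, 55M30}

\thanks{Keywords: compact foliation, $h$-principle, periodic orbit conjecture,
convex integration}

\maketitle

\section{Introduction}\label{sec-intro}

A foliation is {\it compact} if each of its leaves is compact, and is
{\it compact Hausdorff} if, in addition, its leaf space is Hausdorff. On a
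closed manifold, the second condition holds exactly when the volumes of the
leaves are bounded \cite{Epstein1976}. It is automatic in codimensions one and
two \cite{Epstein1972,EMS1977,Vogt1976}. It can fail in every higher
codimension, as the examples of Sullivan and Thurston \cite{Sullivan1976} and
of Epstein and Vogt \cite{EV1978} show.

A compact Hausdorff foliation is a generalized Seifert fibration, and its
presence strongly restricts the ambient manifold. If its leaves are tori, the
Euler characteristic of the manifold vanishes. A smooth compact Hausdorff
foliation is Riemannian, so a non-trivial one on a sphere has dimension $1$,
$3$ or $7$ \cite{LW2016}. Hurder and Walczak \cite{HW2016} characterized the
Hausdorff foliations among the compact ones by the finiteness of their
transverse saturated Lusternik--Schnirelmann category. They also stressed that
the remaining compact foliations have no general structure theory.

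A first question for such a theory is whether compactness of the leaves, by
itself, restricts the topology of the manifold or of the tangent plane field.
The non-Hausdorff examples above are explicit constructions on specially chosen
manifolds. Vogt constructed compact foliations of Euclidean spaces and of some
other open manifolds \cite{Vogt1989,Vogt1993}. When no condition is placed on
the leaves, Thurston's theorem \cite{Thurston1974} reduces the existence of a
foliation to the homotopy theory of Haefliger's classifying space. Together
with the work of Tsuboi \cite{Tsuboi1985,Tsuboi1989}, it shows that for finite
$r$ every $k$-plane field of large enough codimension is homotopic to a
$C^r$-foliation. Thurston's construction, however, creates non-compact leaves.

Our main result is that in high codimension, compactness imposes no restriction
at all. Throughout, $k$ and $r$ are positive integers, and a
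{\it $C^r$-foliation} is one whose tangent plane field is of class $C^r$.

\begin{thm}\label{thm-main}
Let $M$ be a closed smooth manifold of dimension $n\geq 300\,rk^2$. Then every
$k$-plane field on $M$ is homotopic to the tangent field of a $C^r$-foliation
all of whose leaves are smoothly embedded $k$-tori.
\end{thm}

This is the case $W=\emptyset$, applied to each component of $M$, of the
following extension theorem.

\begin{thm}\label{thm-relative}
Let $M$ be a closed connected smooth manifold of dimension $n\geq 300\,rk^2$,
and let $\xi$ be a $k$-plane field on $M$. Let $W\subset M$ be a compact
submanifold of codimension zero, possibly empty, with $M\sm W$ non-empty and
connected. Let $\F_0$ be a $C^r$-foliation of $\Int W$ whose tangent field is
homotopic to $\xi|\Int W$. Then there are a $C^r$-foliation $\F$ of $M$ and an
open saturated set $V\subset M$ such that:
\begin{enumerate}
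\item $T\F$ is homotopic to $\xi$;
\item $(V,\F|V)$ is $C^\infty$-diffeomorphic to $(\Int W,\F_0)$;
\item every leaf in $M\sm V$ is a smoothly embedded $k$-torus.
\end{enumerate}
\end{thm}

Let $v(n)$ denote the maximal number of pointwise independent vector fields on
$S^n$. It was computed by Adams \cite{Adams1962}.

\begin{cor}\label{cor-spheres}
For each $r$ there is an $n_0$ such that, for $n\geq n_0$ and $1\leq k\leq n/2$,
the following are equivalent:
\begin{enumerate}
\item $S^n$ has a $C^r$-foliation by $k$-tori;
\item $S^n$ has a compact $C^r$-foliation of dimension $k$;
\item $k\leq v(n)$.
\end{enumerate}
\end{cor}
\proof
If $S^n$ has a $k$-plane field and $2k\leq n$, then $k\leq v(n)$ by
\cite[Theorem 27.16]{Steenrod1951}. Adams' theorem gives
$v(n)\leq 2\log_2(n+1)+1$. Hence $n\geq 300\,r\,v(n)^2$ for large $n$, and then
(3) implies (1) by Theorem~\ref{thm-main}.
\endproof

Theorem~\ref{thm-main} has no hypothesis on the fundamental group or on the
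Euler characteristic. Applying it to the tangent field of one factor of a
product, we obtain:

\begin{cor}\label{cor-euler}
A product of at least $600\,r$ closed surfaces of genus two has a
$C^r$-foliation by $2$-tori. In particular, a closed manifold foliated by tori
can be aspherical and have non-zero Euler characteristic.
\end{cor}

By the Reeb Stability Theorem, the compact simply connected leaves of a
foliation fill an open set. The next corollary shows that this set need not be
closed, even when all leaves are compact. More generally, no condition on the
topology of the leaves in an open set forces a compact foliation to be
Hausdorff.

\begin{cor}\label{cor-reeb}
Let $L$ be a closed connected $k$-manifold which is not diffeomorphic to the
torus, and let $q\geq 300\,rk^2$. Then $L\times S^q$ has a compact
$C^r$-foliation with an open saturated set $V\cong L\times\mR^q$, whose leaves
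are copies of $L$ of unbounded volume. All other leaves are tori, and the
transverse saturated category is infinite.
\end{cor}
\proof
Apply Theorem~\ref{thm-relative} to $\xi=TL$ and the product foliation of
$W=L\times D^q$. The set $V$ is not closed, so it accumulates on a torus leaf.
If the leaves in $V$ had bounded volume, those passing close enough to this
torus would be finite coverings of it \cite[Corollary 2.7]{HW2016}, and $L$
would be a torus. The last claim follows from \cite[Corollary 1.3]{HW2016}.
\endproof

Some bound on the codimension is necessary, by the results in codimension two
recalled above, but we do not expect ours to be sharp. The method does not
reach $r=\infty$. In that case, even the existence of a foliation with
arbitrary leaves in a given homotopy class is tied to the Haefliger--Thurston
conjecture; see \cite[Question 9.1]{NY2025}.

The proof rests on an absorption property, Proposition~\ref{prop-absorb}. We
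construct a closed solvmanifold $P$, depending only on $k$ and $r$, which is
fibered by $k$-tori. Suppose that $S\cong P\times\mR^d$ is a closed submanifold
of a manifold $U$, and that $\F$ is a foliation of $U\sm S$ in a suitable
homotopy class. No control of $\F$ near $S$ is assumed. We show that after a
diffeomorphism of $U\sm S$, the foliation $\F$ and the tori in $S$ fit together
to form a $C^r$-foliation of $U$. The old leaves are moved but never cut, so
compact leaves remain compact. We then cut $M$ into countably many pieces of
the form $P\times\mR^d$, and absorb them one at a time.

Each stage of the absorption adapts a known idea. The first is Gromov's convex
integration \cite{Gromov1986}, with the corrugation formula of Theilli\`ere
\cite{Theilliere2022}, arranged here so as to produce diffeomorphisms. The
second is a twist in the manner of Nash \cite{Nash1954}. The third runs the
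suspension of a nilmanifold automorphism of the Borel--Smale type
\cite{Smale1967}, and uses a bunching estimate of the kind found in
\cite{HPS1977}; the trade of codimension for differentiability also occurs in
\cite{Tsuboi1985}. The last is a form of the mechanism in Thurston's Heisenberg
example, described in \cite{Sullivan1976}. The decomposition of $M$ starts from
Asimov's round handles \cite{Asimov1975}.

The paper is organized as follows. In \S2 we fix conventions and construct $P$.
In \S3 we prove the convex integration result. The absorption property is
established in \S4, and the decomposition of $M$ in \S5. In \S6,
Theorem~\ref{thm-relative} is deduced from Propositions~\ref{prop-absorb} and
\ref{prop-strata}.

\section{Preliminaries}\label{sec-prelims}

Manifolds, submanifolds and diffeomorphisms are of class $C^\infty$. Plane
fields and their homotopies are only assumed continuous, unless more is stated.
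By the Frobenius Theorem, an involutive $C^r$ plane field defines a
$C^r$-foliation, and every closed connected integral manifold of full dimension
is a leaf.

If $\Gamma$ is a lattice in a Lie group $G$, we identify the Lie algebra of $G$
with the vector fields on $\Gamma\backslash G$ induced by left-invariant
fields. The group $G$ acts on $\Gamma\backslash G$ on the right. For maps $g$
into $\Gamma\backslash G$ and $h$ into $G$, we have
\begin{equation}\label{eq-product}
(gh)^{-1}d(gh)=\Ad(h^{-1})\,(g^{-1}dg)+h^{-1}dh \ .
\end{equation}

\subsection{Heisenberg groups}\label{subsec-heisenberg}

For a commutative ring $R$, let $H_e(R)$ be the group of triples $(a,b,z)$,
where $a$ is a $k\times e$ matrix over $R$, $b\in R^e$ and $z\in R^k$, with
product
$$(a,b,z)\,(a',b',z')=(a+a',\ b+b',\ z+z'+ab') \ .$$
For a map $h=(a,b,z)$ into $H_e(\mR)$,
\begin{equation}\label{eq-MC}
h^{-1}dh=(da,\ db,\ dz-a\,db) \ .
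\end{equation}

Let $Q'=H_{k+1}(\mZ)\backslash H_{k+1}(\mR)$, and let $\fg'$ be the Lie algebra
of $H_{k+1}(\mR)$. The central elements $(0,0,z)$ define a free action of the
torus $\mR^k/\mZ^k$ on the closed manifold $Q'$. Denote its generators by
$Z_1,\ldots,Z_k\in\fg'$, and write $Z(z)=\sum z_iZ_i$ for $z\in\mR^k$.

\subsection{A bunched flow}\label{subsec-flow}

Choose a totally real number field of degree $m=2r+2$, with ring of integers
$\cO$ and real embeddings $\sigma_1,\ldots,\sigma_m$. By Dirichlet's Unit
Theorem, the vectors $(\log\sigma_i(u))_i$, for $u$ a totally positive unit,
form a lattice in the hyperplane $\sum\lambda_i=0$ of $\mR^m$. The conditions
$$\lambda_1>0\ ,\qquad -\lambda_1/(2r)<\lambda_i<0\quad (2\leq i\leq m)$$
define an open cone in this hyperplane, which contains $(2r+1,-1,\ldots,-1)$.
So we can fix a totally positive unit $u$ for which the numbers
$\lambda_i=\log\sigma_i(u)$ satisfy them. Set $\lambda=\lambda_1$ and
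$\kappa=\max_{i\geq 2}(-2\lambda_i)$, so that
\begin{equation}\label{eq-bunching}
0<r\kappa<\lambda \ .
\end{equation}

Let $H=H_{2k+6}(\mR)$. The embeddings $\sigma_i$ make $H_{2k+6}(\cO)$ a
cocompact lattice in $H^m$. Let $\delta_t$ be the automorphism of $H^m$ given
on the $i$-th factor by
$$(a,b,z)\mapsto(e^{\lambda_it}a,\ e^{\lambda_it}b,\ e^{2\lambda_it}z) \ .$$
Then $\delta_1$ restricts to the automorphism $(a,b,z)\mapsto(ua,ub,u^2z)$ of
the lattice. Form the semidirect product $G=H^m\rtimes\mR$, where the generator
$D$ of $\mR$ satisfies $\exp(-tD)\,h\,\exp(tD)=\delta_t(h)$. The subgroup
$\Gamma$ generated by $H_{2k+6}(\cO)$ and $\exp D$ is a cocompact lattice in
$G$. Set $Q=\Gamma\backslash G$. From now on, $H\subset G$ denotes the first
factor of $H^m$.

The coordinate directions in $H^m$, together with $D$, form a basis of the Lie
algebra $\fg$ of $G$. Each basis vector $Y$ has a {\it weight} $\nu(Y)$,
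defined by $\Ad(\exp(-tD))Y=e^{\nu(Y)t}Y$. Let $E_1,\ldots,E_k$ be the
$z$-directions of $H$. Then
\begin{equation}\label{eq-weights}
\nu(E_i)=2\lambda\ ,\qquad -\kappa\leq\nu(Y)\leq\lambda\quad
\text{for every other basis vector } Y \ .
\end{equation}
Let $\theta$ be the $\mR^k$-valued $1$-form on $Q$ which records the
coefficients of $E_1,\ldots,E_k$ in this basis. We write $e_1,\ldots,e_k$ for
the standard basis of $\mR^k$.

\begin{lemma}\label{lem-ab}
There are smooth maps $a'$ from $Q$ to the $k\times(k+1)$ matrices, and
$b'\colon Q\to\mR^{k+1}$, such that $-a'\,db'(E_i)=e_i$ for $1\leq i\leq k$.
\end{lemma}
\proof
Let $E$ be the span of the $E_i$. Consider the open relation which requires
$db'$ to be injective on $E$. Fix a tangent hyperplane and a linear map from it
to $\mR^{k+1}$. The extensions of this map to the tangent space form a copy of
$\mR^{k+1}$. The set of those injective on $E$ is empty, or everything, or the
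complement of an affine subspace of dimension $k-1$. So the relation is ample.
It has a formal solution, as $E$ is trivial. By Gromov's theorem, an open ample
first order relation with a formal solution has a smooth solution
\cite{Gromov1986}, \cite[Chapter 18]{EM2002}. Given such a $b'$, let $-a'$ be a
smooth left inverse of the matrix with columns $db'(E_i)$.
\endproof

\subsection{The model manifold}\label{subsec-model}

Set $P=Q\times Q'$. This manifold is closed, connected and parallelizable, and
has dimension
$$p=(2r+2)(2k^2+9k+6)+1+(k^2+3k+1)\ \leq\ 74\,rk^2 \ .$$
For the rest of the paper we assume that
\begin{equation}\label{eq-dimension}
n\geq 4p+2 \ ,
\end{equation}
which holds if $n\geq300\,rk^2$. In particular, $n-p\geq k+2$. On any product
$P\times N$, we let $\cZ$ denote the foliation by the $k$-tori tangent to
$Z_1,\ldots,Z_k$.

\begin{lemma}\label{lem-trivial}
Any two $k$-plane fields on $P\times\mR^{n-p}$ which are trivial as vector
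bundles are homotopic.
\end{lemma}
\proof
Each is spanned by a $k$-frame field. The Stiefel manifold of $k$-frames in
$\mR^n$ is $(n-k-1)$-connected and $p\leq n-k-1$, so the two frame fields are
homotopic.
\endproof

\section{Properties of directed plane fields}\label{sec-directed}

In this section, we show that a homotopy of plane fields can be replaced by a
diffeomorphism, if only a weak transversality condition is required at the end.
Let $N$ be an $n$-manifold without boundary, not necessarily compact, and let
$C\subset N$ be closed. Let $\pi$ be a smooth $\mR^{k+2}$-valued $1$-form
defined near $C$, which is surjective on each tangent space.

\begin{defn}\label{def-directed}
A $k$-plane field $\eta$ on $N$ is {\em $\pi$-directed} if $\pi$ is injective
on $\eta_x$ for every $x\in C$.
\end{defn}

\begin{prop}\label{prop-directed}
Let $\eta_s$, $0\leq s\leq1$, be a homotopy of $k$-plane fields on $N$ which is
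constant near a compact set $K$, and suppose that $\eta_1$ is $\pi$-directed.
Then there is a diffeomorphism $\varphi$ of $N$, equal to the identity on $K$,
such that $\varphi_*\eta_0$ is homotopic to $\eta_1$ through $\pi$-directed
fields.
\end{prop}

We use the basic lemma of convex integration, in the form given in
\cite[Proposition 3.1]{MDN2022}.

\begin{lemma}\label{lem-loops}
Let $\Lambda$ be a finite dimensional vector space, let
$\Omega\subset\mR^n\times\Lambda$ be open, and let $w\colon\mR^n\to\Lambda$ be
a smooth map which vanishes near a compact set $K'$. Suppose that for each $x$,
we have $w(x)\in\Omega_x$, and the convex hull of the component of $\Omega_x$
containing $w(x)$ contains $0$. Then there is a smooth map
$\gamma\colon\mR^n\times[0,1]\times\mR/\mZ\to\Lambda$, vanishing for $x$ near
$K'$, with
$$\gamma(x,t,s)\in\Omega_x\ ,\qquad\gamma(x,0,s)=w(x)\ ,\qquad
\int_0^1\gamma(x,1,s)\,ds=0 \ .$$
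\end{lemma}

A {\it shear} is an automorphism of $TN$ which is the identity outside a chart
$\mR^n\subset N$, and in that chart has the form $I+w(x)\otimes\ell$. Here
$\ell$ is a non-zero linear form, and $w\colon\mR^n\to\ker\ell$ is smooth with
compact support.

\begin{lemma}\label{lem-shear}
Let $A$ be a shear, and $\eta$ a $k$-plane field such that $A\eta$ is
$\pi$-directed. Let $O$ be a neighborhood of the support of $A$. Then there is
a diffeomorphism $\psi$ supported in $O$, as $C^0$-close to the identity as
desired, such that $\psi_*\eta$ and $A\eta$ are joined by a homotopy of
$\pi$-directed fields supported in $O$.
\end{lemma}
\proof
We may assume that $O$ is a bounded open set in the chart. Set
$\Lambda=\ker\ell$. Let $\Omega$ be the open set of pairs
$(x,w')\in\mR^n\times\Lambda$ such that either $x\notin C$, or $\pi$ is
injective on $(I+w'\otimes\ell)\eta_x$. By hypothesis, $w(x)\in\Omega_x$.

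If $x\notin C$ or $\eta_x\subset\Lambda$, then $\Omega_x=\Lambda$. Otherwise,
write $\eta_x=\eta'\oplus\mR v$, with $\eta'\subset\Lambda$ and $\ell(v)=1$.
The form $\pi$ is injective on $\eta'\subset A\eta_x$, so
$$\Lambda\sm\Omega_x=\{w'\in\Lambda\mid\pi(v+w')\in\pi(\eta')\} \ .$$
As $\dim\pi(\Lambda)\geq k+1$ and $\dim\pi(\eta')=k-1$, this set is empty or an
affine subspace of codimension at least two. In all cases $\Omega_x$ is
connected, with convex hull $\Lambda$. Apply Lemma~\ref{lem-loops} with
$K'=\partial O$, and redefine $\gamma$ to be $0$ for $x\notin O$.

For a large number $R$, set
$$\psi(x)=x+\frac1R\int_0^{R\ell(x)}\gamma(x,1,s)\,ds\ ,\qquad
\eta^t_x=\bigl(I+\gamma(x,t,R\ell(x))\otimes\ell\bigr)\,\eta_x \ .$$
The integral is periodic in its upper limit. Hence, uniformly in $x$,
\begin{equation}\label{eq-corrugation}
\psi(x)=x+O(1/R)\ ,\qquad d\psi_x=I+\gamma(x,1,R\ell(x))\otimes\ell+O(1/R) \ .
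\end{equation}
Since $\ell(\gamma)=0$, we have $\det d\psi=1+O(1/R)$. For large $R$, the map
$\psi$ is therefore a proper local diffeomorphism of $\mR^n$, and so is a
diffeomorphism. It is the identity outside $O$.

The fields $\eta^t$ form a $\pi$-directed homotopy from $A\eta$ to $\eta^1$.
As $\ell\circ\psi=\ell$, the estimates \eqref{eq-corrugation} and uniform
continuity show that the $C^0$-distance from $\psi_*\eta$ to $\eta^1$ tends to
$0$ as $R\to\infty$. For $x\in C\cap\overline O$, the planes $\eta^1_x$ lie in
a compact set, independent of $R$, of planes on which $\pi$ is injective. So
for large $R$ the short geodesic homotopy from $\eta^1$ to $\psi_*\eta$ is
$\pi$-directed.
\endproof

\proof[Proof of Proposition~\ref{prop-directed}]
Cover the homotopy by a path $G_s$ of automorphisms of $TN$ of determinant $1$,
with $G_0=I$, $G_s\eta_0=\eta_s$, and $G_s=I$ near $K$. Being directed is an
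open condition in the fine topology. So after a fine approximation of $G_s$,
and the replacement of $\eta_1$ by $G_1\eta_0$, we may assume that $G_s$ is
smooth.

We first factor $G_1$ into shears. Take a partition of unity with compact
supports, subordinate to a locally finite family of charts, and split each of
its functions into many equal parts. The partial sums are functions
$0=s_0\leq s_1\leq\cdots$ on $N$ which are eventually $1$ on each compact set.
Each $G_{s_j}G_{s_{j-1}}^{-1}$ is compactly supported in one chart, and is as
close to $I$ there as we wish. Now $\mathfrak{sl}_n(\mR)$ has a basis
$\{w_i\otimes\ell_i\}$ with $\ell_i(w_i)=0$, and the map
$(t_i)\mapsto\prod_i(I+t_i\,w_i\otimes\ell_i)$ is a diffeomorphism from a
neighborhood of $0$ to a neighborhood of $I$ in $SL_n(\mR)$. Thus each
$G_{s_j}G_{s_{j-1}}^{-1}$ is a finite product of shears, which are trivial
wherever it is trivial. We obtain
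$$G_1=\cdots A_3A_2A_1 \ ,$$
where the $A_j$ are shears whose supports have a locally finite family of
neighborhoods $O_j$ disjoint from $K$.

Set $B_j=\cdots A_{j+2}A_{j+1}$ and $\zeta_0=\eta_0$, so that
$B_0\zeta_0=\eta_1$. Suppose that $B_{j-1}\zeta_{j-1}$ is $\pi$-directed; that
is, $A_j\zeta_{j-1}$ is $(\pi\circ B_j)$-directed. Apply Lemma~\ref{lem-shear}
with the form $\pi\circ B_j$ to obtain $\psi_j$, and set
$\zeta_j=(\psi_j)_*\zeta_{j-1}$. Then $B_{j-1}\zeta_{j-1}$ and $B_j\zeta_j$ are
joined by a $\pi$-directed homotopy supported in $O_j$. We also require that
$\psi_j$ move points by less than $2^{-j}$, for a fixed complete Riemannian
metric on $N$.

The compositions $\psi_j\circ\cdots\circ\psi_1$ and their inverses then
stabilize on each compact set, so they converge to a diffeomorphism $\varphi$,
which is the identity on $K$. On each compact set, $B_j=I$ and
$\zeta_j=\varphi_*\eta_0$ for large $j$. The locally finite concatenation of
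the homotopies above joins $\eta_1$ to $\varphi_*\eta_0$.
\endproof

\section{Absorption along a submanifold}\label{sec-absorb}

In this section, we prove that a foliation defined in the complement of a copy
of $P\times\mR^d$ can be moved so that it extends by tori.

\begin{prop}\label{prop-absorb}
Let $U$ be an $n$-manifold without boundary, and $\xi$ a $k$-plane field on
$U$. Let $S\cong P\times\mR^d$ be a submanifold which is a closed subset of
$U$, and assume that its normal bundle and $\xi|S$ are trivial. Let $\F$ be a
$C^r$-foliation of $U\sm S$ with $T\F$ homotopic to $\xi|U\sm S$, and let
$K\subset U\sm S$ be compact.

Then there is a diffeomorphism $\Phi$ of $U\sm S$, equal to the identity on
$K$, such that the leaves of $\Phi_*\F$ and the leaves of $\cZ$ on $S$ together
form a $C^r$-foliation of $U$, whose tangent field is homotopic to $\xi$.
\end{prop}

If $S$ has codimension zero, then it is a component of $U$, and the claim
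follows from Lemma~\ref{lem-trivial}. So assume that the codimension is
positive. The map $\Phi$ will be a composition
$\varphi_4\circ\varphi_3\circ\varphi_2\circ\varphi_1$. The first factor makes
the foliation directed, and the second makes $\theta$ a coframe on its leaves
near $S$. The third makes it converge in the $C^r$-sense, as we approach $S$,
to the span of the $E_i$. The fourth turns this span into the tangent field of
$\cZ$.

\subsection{Markings}\label{subsec-markings}

Choose a closed tubular neighborhood of $S$ which is a closed subset of $U$ and
is disjoint from $K$. Identify its interior with
$$T=Q\times Q'\times\mR^{n-p} \ .$$
We write points of $T$ as $(g,g',y)$, where
$y=(y_1,\ldots,y_{n-p})=(y',y'')$ with $y'\in\mR^d$, and $S=\{y''=0\}$. The
sets $T_c=\{|y''|\leq c\}$ are closed in $U$. Fix a smooth function
$\beta(y'')$ with values in $[0,1]$, equal to $1$ on $T_{1/2}$ and supported in
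$\Int T_1$, and extend it by zero to $U$. We use Definition~\ref{def-directed}
with
$$N=U\sm S\ ,\qquad C=T_1\sm S\ ,\qquad\pi=(dy_1,\ldots,dy_{k+2}) \ .$$

A {\it marked field} is a pair $(\eta,\alpha)$, where $\eta$ is a
$\pi$-directed field on $U\sm S$, and $\alpha\colon\eta|C\to\mR^k$ is a
continuous trivialization. For $0\leq s\leq1$, consider the planes
\begin{equation}\label{eq-completion}
\{(1-s\beta)\,v+s\beta\,Z(\alpha v)\mid v\in\eta_x\} \ .
\end{equation}
They have dimension $k$, because $\pi$ vanishes on the $Z_i$ and is injective
on $\eta|C$. For $s=1$, this field equals $T\cZ$ on $T_{1/2}\sm S$, so it
extends to a plane field on $U$. We call the extension the {\it completion} of
$(\eta,\alpha)$, and say that $(\eta,\alpha)$ is {\it admissible} if its
completion is homotopic to $\xi$ on $U$.

Admissibility is preserved by homotopies of marked fields. In particular, it is
preserved by any isotopy of $U\sm S$ which starts at the identity, is supported
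in $T_1\sm S$, and preserves $y$. We call such an isotopy {\it vertical}.

\begin{lemma}\label{lem-step1}
There is a diffeomorphism $\varphi_1$ of $U\sm S$, equal to the identity on
$K$, such that $(\varphi_1)_*T\F$ has an admissible marking.
\end{lemma}
\proof
We are free to change $\xi$ by a homotopy on $U$. By Lemma~\ref{lem-trivial},
we may assume that on $T_1$ it is spanned by
$\partial/\partial y_1,\ldots,\partial/\partial y_k$. Let $\eta_s$ be a
homotopy from $T\F$ to $\xi$ on $U\sm S$. Choose $\beta'\colon U\to[0,1]$ equal
to $0$ near $K$ and to $1$ on $T_1$. Replacing $\eta_s$ by $\eta_{s\beta'}$,
and $\xi$ by $\eta_{\beta'}$ off $S$, we may assume that the homotopy is
constant near $K$.

The form $(dy_1,\ldots,dy_k)$ is a marking of $\xi|U\sm S$. It is admissible,
since in this case the homotopy \eqref{eq-completion} is defined on all of $U$.
Take $\varphi_1$ from Proposition~\ref{prop-directed}, and carry the marking
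along the directed homotopy which that proposition provides.
\endproof

\subsection{Twisting}\label{subsec-twist}

\begin{lemma}\label{lem-step2}
Let $(\eta,\alpha)$ be admissible. Then there is a vertical isotopy, ending at
a map $\varphi_2$, such that $(\varphi_2)_*\eta$ has an admissible marking
which equals the restriction of $\theta$ over $T_{1/4}\sm S$.
\end{lemma}
\proof
As $\pi$ is injective on $\eta|C$, every $\mR^k$-valued form on $\eta|C$ is a
combination of $dy_1,\ldots,dy_{k+2}$ with continuous coefficients. By
approximation, there are smooth maps $c_1,\ldots,c_{k+2}\colon C\to\mR^k$ such
that
\begin{equation}\label{eq-c}
\Bigl|\,\theta(v)-\alpha(v)-\sum_{l=1}^{k+2}c_l\,dy_l(v)\Bigr|\ \leq\
\tfrac14\,|\alpha(v)|\qquad\text{for all } v\in\eta|C \ .
\end{equation}
Let $y_0$ be the constant function $1$, and set $c_0=-\sum_{l=1}^{k+2}c_ly_l$.
Let $\mu$ be a smooth positive function of $y$, defined for $y''\neq0$, to be
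chosen below. For $0\leq l\leq k+2$, define a column vector and a row vector by
$$b_l=\mu\begin{pmatrix}\cos(y_l/\mu^2)\\ \sin(y_l/\mu^2)\end{pmatrix},\qquad
b_l^\perp=\mu\,\bigl(-\sin(y_l/\mu^2),\ \cos(y_l/\mu^2)\bigr) \ .$$
Then $b_l^\perp\,db_l=\mu^2\,d(y_l/\mu^2)=dy_l-2y_l\,d\mu/\mu$. Let
$b\in\mR^{2k+6}$ have blocks $b_l$, and let $a$ be the $k\times(2k+6)$ matrix
with blocks $c_lb_l^\perp$. By the choice of $c_0$, the terms involving $d\mu$
cancel, and
\begin{equation}\label{eq-adb}
a\,db=\sum_{l=1}^{k+2}c_l\,dy_l \ .
\end{equation}

On each compact fiber $P\times\{y\}$, the maps $a$, $b$ and their first
derivatives along the fiber are bounded by $\mu(y)$ times a continuous function
of $y$, which does not depend on $\mu$. For $0\leq s\leq1$, consider the maps
$$(g,g',y)\mapsto\bigl(g\cdot(s\beta a,\,s\beta b,\,0),\ g',\ y\bigr) \ ,$$
where the triple is an element of $H\subset G$. If $\mu$ is small enough at
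each point, they restrict to maps of each $Q\times\{(g',y)\}$ which are
$C^1$-close to the identity, and hence are diffeomorphisms. So they form a
vertical isotopy. Let $\varphi_2$ be the map for $s=1$.

Set $h=(a,b,0)$, and let $v_Q\in\fg$ be the $Q$-component of a tangent vector
$v$. Over $T_{1/2}\sm S$, the formulas \eqref{eq-product}, \eqref{eq-MC} and
\eqref{eq-adb} give
$$\varphi_2^*\theta\,(v)=\theta\bigl(\Ad(h^{-1})\,v_Q\bigr)
-\sum_{l=1}^{k+2}c_l\,dy_l(v) \ .$$
Take $\mu$ so small that, for $v\in\eta$, the first term differs from
$\theta(v)$ by at most $\frac14|\alpha(v)|$. By \eqref{eq-c}, we then have
$|\varphi_2^*\theta(v)-\alpha(v)|\leq\frac12|\alpha(v)|$. So over
$T_{1/2}\sm S$, every convex combination of $\theta$ and $(\varphi_2)_*\alpha$
trivializes $(\varphi_2)_*\eta$. A linear homotopy, cut off between $T_{1/4}$
and $T_{1/2}$, gives the required marking.
\endproof

\subsection{Stretching}\label{subsec-stretch}

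Now let $\eta=(\varphi_2\circ\varphi_1)_*T\F$, with the marking given by
Lemmas~\ref{lem-step1} and \ref{lem-step2}. The {\it frame fields} on $T$ are
the basis vectors of $\fg$, the coordinate basis of $\fg'$, and the fields
$\partial_l=\partial/\partial y_l$. We give weight $0$ to the last two kinds.
On $T_{1/4}\sm S$, the field $\eta$ has the frame
\begin{equation}\label{eq-frame}
X_i=E_i+\sum_Yf_{iY}\,Y\ ,\qquad1\leq i\leq k \ ,
\end{equation}
dual to the marking. The sum is over the frame fields other than
$E_1,\ldots,E_k$. The functions $f_{iY}$ are of class $C^r$, but we have no
bound on them as we approach $S$.

Choose a smooth function $\rho\geq0$ on $\mR^{n-p}$, vanishing exactly on
$\{y''=0\}$, such that $\tau=1/\rho$ has the following property:
\begin{equation}\label{eq-tau}
|Y_1\cdots Y_j\,f_{iY}|\leq\tau\quad\text{on } T_{1/4}\sm S \ ,
\end{equation}
for all $0\leq j\leq r$ and all frame fields $Y_1,\ldots,Y_j$. As $P$ is
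compact, this only asks that $\rho$ lie below a positive continuous function on
$\{y''\neq0\}$. So we may take $\rho=\sum\e_j\rho_j$, where $\{\rho_j\}$ is a
partition of unity on $\{y''\neq0\}$ with compact supports, and the constants
$\e_j>0$ decrease fast enough.

The estimates which follow are understood to hold in a neighborhood of each
point of $S$, with constants depending on that point. Derivatives are taken
along the frame fields. A smooth function on $T_{1/4}\sm S$ is {\it moderate}
if each of its derivatives, including the function itself, is bounded by a
polynomial in $\tau$. For example, $\tau$ is moderate, since $\rho$ is smooth.
A $C^r$-function is {\it negligible} if its derivatives of orders
$0,\ldots,r$ are $O(e^{-\e\tau})$ for some $\e>0$. A vector field is negligible
if its coefficients are. The product of a moderate function and a negligible
function is negligible. As $\rho=O(|y''|)$, we have $e^{-\e\tau}=O(|y''|^j)$
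for every $j$. So a negligible function, extended by zero over $S$, is of class
$C^r$.

Define
$$\varphi_3(g,g',y)=\bigl(g\cdot\exp(\beta\tau D),\ g',\ y\bigr) \ .$$
Replacing $\beta$ by $s\beta$ shows that $\varphi_3$ is the end of a vertical
isotopy.

\begin{lemma}\label{lem-step3}
The vector fields $e^{-2\lambda\tau}(\varphi_3)_*X_i-E_i$ are negligible.
\end{lemma}
\proof
Near $S$ we have $\beta=1$, and \eqref{eq-product} gives
\begin{equation}\label{eq-push}
(\varphi_3^{\pm1})_*Y=e^{\pm\nu(Y)\tau}\,Y\ ,\qquad
(\varphi_3^{\pm1})_*\partial_l=\partial_l\pm(\partial_l\tau)\,D \ ,
\end{equation}
for the frame fields $Y$ in $\fg$ or $\fg'$. Hence, by \eqref{eq-frame},
$$e^{-2\lambda\tau}(\varphi_3)_*X_i-E_i=
\sum_Y(f_{iY}\circ\varphi_3^{-1})\cdot e^{-2\lambda\tau}(\varphi_3)_*Y \ .$$
In this sum $\nu(Y)\leq\lambda$, by \eqref{eq-weights}. So the coefficients of
$e^{-2\lambda\tau}(\varphi_3)_*Y$, and each of their derivatives, are bounded
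by $e^{-\lambda\tau}$ times a polynomial in $\tau$.

For a function $f$ and a frame field $Y'$, we have
$$Y'(f\circ\varphi_3^{-1})=\bigl(((\varphi_3^{-1})_*Y')f\bigr)\circ\varphi_3^{-1} \ .$$
By \eqref{eq-push} and \eqref{eq-weights}, the coefficients of
$(\varphi_3^{-1})_*Y'$ depend only on $y$. They and their derivatives are
bounded by $e^{\kappa\tau}$ times a polynomial in $\tau$. By induction and
\eqref{eq-tau}, the derivatives of $f_{iY}\circ\varphi_3^{-1}$ of order
$j\leq r$ are bounded by $e^{j\kappa\tau}$ times a polynomial in $\tau$.

Thus the derivatives of the sum up to order $r$ are bounded by
$e^{(r\kappa-\lambda)\tau}$ times a polynomial in $\tau$. The lemma follows
from \eqref{eq-bunching}.
\endproof

\subsection{Extension by tori}\label{subsec-extend}

Let $a'$ and $b'$ be as in Lemma~\ref{lem-ab}. Define
$$h'(g,y)=\bigl(\beta\tau\,a'(g),\ \beta\tau\,b'(g),\ 0\bigr)\in H_{k+1}(\mR)\ ,
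\qquad\varphi_4(g,g',y)=\bigl(g,\ g'\cdot h'(g,y),\ y\bigr) \ .$$
This map is again the end of a vertical isotopy. By \eqref{eq-product}, the
maps $\varphi_4^{\pm1}$ send frame fields to combinations of frame fields whose
coefficients are polynomials in the entries of $h'$ and their first
derivatives. These coefficients are moderate functions of $(g,y)$. Since
$\varphi_4$ preserves $(g,y)$, the chain rule shows that $(\varphi_4)_*$ takes
negligible vector fields to negligible vector fields.

As $E_i\tau=0$, the formulas \eqref{eq-product} and \eqref{eq-MC} and
Lemma~\ref{lem-ab} give, near $S$,
$$(\varphi_4)_*E_i=E_i+\tau J_i+\tau^2Z_i\ ,\qquad
J_i=\bigl(da'(E_i),\ db'(E_i),\ 0\bigr) \ .$$
Here $J_i$ is a smooth map from $Q$ to $\fg'$, and so is a smooth vector field
on all of $T$.

\proof[Proof of Proposition~\ref{prop-absorb}]
Let $\Phi=\varphi_4\circ\varphi_3\circ\varphi_2\circ\varphi_1$, which is the
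identity on $K$. Near $S$, the field $\Phi_*T\F$ is spanned by the vector
fields $X_i'=\rho^2e^{-2\lambda\tau}(\varphi_4\circ\varphi_3)_*X_i$. By
Lemma~\ref{lem-step3} and the last formula,
\begin{equation}\label{eq-final}
X_i'=Z_i+\rho\,J_i+\rho^2E_i+(\text{a negligible field}) \ .
\end{equation}
So $X_i'$ extends over $S$ as a $C^r$ vector field, equal to $Z_i$ along $S$.
Therefore $\Phi_*T\F$ extends to a $C^r$ plane field $\overline\eta$ on $U$,
which equals $T\cZ$ along $S$. It is involutive on the dense open set $U\sm S$,
hence everywhere. The closed set $S$ is a union of integral tori. Thus the
leaves of $\overline\eta$ are these tori and the leaves of $\Phi_*\F$.

It remains to identify the homotopy class. Push the admissible marking of
$\eta$ forward by $\varphi_4\circ\varphi_3$, and multiply it by the positive
function $\tau^2e^{2\lambda\tau}$. This gives an admissible marking of
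$\Phi_*T\F$, whose dual frame near $S$ is $(X_i')$. For this marking, the
planes \eqref{eq-completion} are spanned near $S$ by the fields
$(1-s)X_i'+sZ_i$, which extend continuously over $S$ by \eqref{eq-final}. So
$\overline\eta$ is homotopic on $U$ to the completion, and hence to $\xi$.
\endproof

\section{Decomposition of the manifold}\label{sec-strata}

In this section, we cut a closed manifold into pieces to which
Proposition~\ref{prop-absorb} applies. Since $\chi(P)=0$, finitely many pieces
would not suffice when $\chi(M)\neq0$ and $W=\emptyset$. We use an infinite
sequence of them, accumulating on one last copy of $P$.

\begin{prop}\label{prop-strata}
Let $M$ and $W$ be as in Theorem~\ref{thm-relative}. Then there are a
submanifold $S_\infty\cong P$ of $M$, and open sets
$U_0\subset U_1\subset\cdots$ with union $M\sm S_\infty$, such that:
\begin{enumerate}
\item $U_0$ is the image of an embedding $\Int W\to M$ which is isotopic to the
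inclusion;
\item for $1\leq i<\infty$, the set $S_i=U_i\sm U_{i-1}$ is a submanifold
diffeomorphic to $P\times\mR^{d_i}$, for some $d_i\geq0$;
\item for $1\leq i\leq\infty$, the submanifold $S_i$ has trivial normal bundle,
and its inclusion in $M$ is null-homotopic.
\end{enumerate}
\end{prop}

A {\it round handle} is a product $S^1\times D^j\times D^{n-1-j}$, attached
along $S^1\times\partial D^j\times D^{n-1-j}$. We recall the main result of
\cite{Asimov1975}.

\begin{thm}[Asimov]\label{thm-asimov}
Let $B$ be a compact connected cobordism of dimension $n\geq4$, from
$\partial_-B$ to $\partial_+B$, where either end may be empty. If
$\chi(B,\partial_-B)=0$, then $B$ is obtained from $\partial_-B\times[0,1]$ by
attaching finitely many round handles.
\end{thm}

Such a decomposition yields a function on $B$ which has the two ends as its
lowest and highest levels, and is regular there. Its critical set is a finite
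union of circles, and near each of them it has the form
\begin{equation}\label{eq-round}
{\rm const}+|x_+|^2-|x_-|^2\ ,\qquad
(t,x_+,x_-)\in S^1\times\mR^{n-1-j}\times\mR^j \ .
\end{equation}

A {\it $P$-function} is a Morse--Bott function each of whose critical manifolds
is a null-homotopic copy of $P$, with trivial positive and negative normal
bundles. The next lemma allows us to replace a critical circle by two copies of
$P$.

\begin{lemma}\label{lem-circle}
There is a $P$-function $F(t,x)$ on $S^1\times\mR^{2p+1}$ which equals $|x|^2$
outside a compact set.
\end{lemma}
\proof
The parallelizable manifold $P$ embeds in $\mR^{2p+1}$. Its normal bundle is
stably trivial of rank greater than $p$, and so is trivial. Thus
$P\times D^{p+1}$ embeds in a ball of dimension $2p+1$.

Form a manifold $Y$ by attaching $P\times D^{p+1}\times[-1,1]$ to
$P\times D^{p+2}$, along two disjoint embeddings of $P\times D^{p+1}$ in
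$P\times S^{p+1}$. The first is the product of the identity of $P$ with the
inclusion of a disk. The second has image in a ball, and is oriented so that
$Y$ is orientable. Then $Y$ carries a Morse--Bott function which has
$\partial Y$ as a regular highest level. Its critical manifolds are two copies
of $P$, of indices $0$ and $1$, with trivial positive and negative normal
bundles.

Up to homotopy, $Y$ is the cone on $P$ with its apex glued to a point of its
base. So $Y\simeq S^1$, and both copies of $P$ are null-homotopic. Moreover,
$Y$ has dimension $2p+2$ and a handle decomposition with indices at most $p+1$.
Dually, it is built on $\partial Y$ from handles of index at least $p+1\geq3$.
Hence $\partial Y$ is connected, and $\pi_1(\partial Y)=\pi_1(Y)=\mZ$.

Remove from $Y$ an open tubular neighborhood $S^1\times\Int D^{2p+1}$ of an
interior circle which generates $\pi_1(Y)$. Both ends of the remaining
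cobordism include by $\pi_1$-isomorphisms. By excision and duality in the
universal cover, it is an $h$-cobordism. The Whitehead group of $\mZ$ vanishes,
so the cobordism is a product by the $s$-cobordism theorem \cite{Milnor1966}.
Thus $Y\cong S^1\times D^{2p+1}$. By uniqueness of collars, we may assume that
the function, after adding a constant, equals $|x|^2$ near the boundary. Extend
it by $|x|^2$.
\endproof

\proof[Proof of Proposition~\ref{prop-strata}]
Let $S_\infty$ be a copy of $P$ with trivial normal bundle, in a ball of
$M\sm W$. Fix a tubular neighborhood $P\times\mR^{n-p}$ of it inside the ball.
For $i\geq1$, let $M_i\subset M$ be the complement of the open tube of radius
$1/i$. Enlarge $M_i$ inside $\Int M_{i+1}$ by small trivial handles of index
$1$ or $2$, to obtain a compact manifold $W_i$ with $\chi(W_i)=\chi(W)$. Set
$W_0=W$.

The cobordisms $B_i=W_i\sm\Int W_{i-1}$ are connected, since $M\sm W$ and
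$\partial M_i$ are connected, while $S_\infty$ and the cores of the handles
have codimension at least two. They satisfy $\chi(B_i,\partial W_{i-1})=0$.
Apply Theorem~\ref{thm-asimov} to each of them. We obtain a proper function
$$f\colon M\sm(S_\infty\cup\Int W)\to[0,\infty) \ ,$$
with regular level $f^{-1}(0)=\partial W$, whose critical set is a locally
finite union of circles of the form \eqref{eq-round}.

Consider one such circle. By \eqref{eq-dimension}, one of $x_+$, $x_-$ has at
least $2p+1$ coordinates. So near the circle we can write
$f={\rm const}\pm|x|^2+q(x')$, where $x\in\mR^{2p+1}$, and $q$ is a
non-degenerate quadratic form in the remaining normal variables $x'$. The
function $F_0=F-|x|^2$ has compact support. Let $\beta'(x')$ be a bump function
with small support, equal to $1$ near $0$. For small $\e>0$, replace $f$ by
$$f\pm\e^2\beta'(x')\,F_0(t,x/\e) \ .$$
For $x'$ near $0$, this is ${\rm const}\pm\e^2F(t,x/\e)+q(x')$. Elsewhere its
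$x'$-derivative is $dq+O(\e^2)$, which does not vanish. After doing this at
every circle, $f$ is a proper $P$-function. By adding small functions which are
constant near the critical manifolds, we may assume that these manifolds
$P_1,P_2,\ldots$ have critical values $0<c_1<c_2<\cdots$.

Choose a complete metric for which the gradient of $f$ is bounded. Each
descending gradient line either reaches $\partial W$, or converges to a point
of some $P_i$. Let $U_0$ be the union of $W$ with the lines of the first kind.
It is $W$ with an open collar $\partial W\times[0,\infty)$ attached, which
gives (1). Let $S_i$ be the set of points whose descending line converges to
$P_i$. By standard Morse--Bott theory \cite{AB1995}, it is a submanifold
diffeomorphic to the positive normal bundle of $P_i$, and its normal bundle is
induced from the negative one. This gives (2) and (3), with
$U_i=U_0\cup S_1\cup\cdots\cup S_i$. The set $U_i$ is open, as it consists of
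$W$ and the points whose descending line enters $\{f<c_{i+1}\}$.

If there happen to be only finitely many $P_i$, we first insert a cancelling
pair of round handles in each $B_i$, so that the sequence is infinite.
\endproof

\section{Proof of Main Theorem}\label{sec-main}

In this section, we prove Theorem~\ref{thm-relative}, and with it
Theorem~\ref{thm-main}. Let $U_i$ and $S_i$ be as in
Proposition~\ref{prop-strata}, and set $U_\infty=M\sm S_\infty$. Each $S_i$ is
null-homotopic, so $\xi|S_i$ is trivial. By Proposition~\ref{prop-strata}(1),
we may regard $\F_0$ as a foliation of $U_0$ with $T\F_0$ homotopic to
$\xi|U_0$.

\begin{lemma}\label{lem-limit}
There are a $C^r$-foliation $\F_\infty$ of $U_\infty$, with $T\F_\infty$
homotopic to $\xi|U_\infty$, and an open embedding
$\Psi_0\colon U_0\to U_\infty$ which carries $\F_0$ to $\F_\infty$, such that
$U_\infty\sm\Psi_0(U_0)$ is a union of leaves which are smoothly embedded tori.
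\end{lemma}
\proof
For each finite $l$, fix compact sets $A_{l,0}\subset A_{l,1}\subset\cdots$ in
$U_l$ whose interiors cover $U_l$. We construct by induction $C^r$-foliations
$\F_i$ of $U_i$, with $T\F_i$ homotopic to $\xi|U_i$, and diffeomorphisms
$\Phi_i$ of $U_{i-1}$. For $l\leq i$, write
$$\Psi_{l,i}=\Phi_i\circ\cdots\circ\Phi_{l+1}\colon U_l\to U_i \ ,$$
where $\Psi_{i,i}$ is the identity.

Given these data up to stage $i$, choose a compact set $K_i\subset U_i$ which
contains all the earlier sets $K_l$, and contains $A_{l,i}$ and
$\Psi_{l,i}(A_{l,i})$ for all $l\leq i$. The submanifold $S_{i+1}$ is closed in
$U_{i+1}$, and its complement is $U_i$. So Proposition~\ref{prop-absorb}
provides a diffeomorphism $\Phi_{i+1}$ of $U_i$, equal to the identity on
$K_i$, and a foliation $\F_{i+1}$ of $U_{i+1}$ in the required homotopy class.
It equals $(\Phi_{i+1})_*\F_i$ on $U_i$, and $\cZ$ on $S_{i+1}$.

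The interiors of the sets $K_i$ cover $U_\infty$, and $\F_j=\F_i$ on
$\Int K_i$ for $j\geq i$. Hence the $\F_i$ stabilize on compact sets, and
define a $C^r$-foliation $\F_\infty$ of $U_\infty$. Likewise,
$\Psi_{l,j}=\Psi_{l,i}$ on $A_{l,i}$ for $j\geq i\geq l$. So the maps
$\Psi_{l,i}$ stabilize to an open embedding $\Psi_l\colon U_l\to U_\infty$,
which carries $\F_l$ to $\F_\infty$.

The map $\Psi_l$ is the identity on $K_l$, so the images $\Psi_l(U_l)$ cover
$U_\infty$. Also $\Psi_{l-1}=\Psi_l\circ\Phi_l$, and so
$\Psi_l(U_l)$ is the disjoint union of $\Psi_{l-1}(U_{l-1})$ and
$\Psi_l(S_l)$. It follows that
$$U_\infty\sm\Psi_0(U_0)=\bigcup_{l\geq1}\Psi_l(S_l) \ .$$
This set is a union of smoothly embedded $k$-tori tangent to $\F_\infty$, each
of which is a leaf.

Finally, $U_\infty$ deformation retracts onto the compact complement of an open
tube around $S_\infty$. On this compact set, $T\F_\infty=T\F_i$ for large $i$,
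and so $T\F_\infty$ is homotopic to $\xi$ there. Two sections of a fiber bundle
which are homotopic over a deformation retract of the base are homotopic. Hence
$T\F_\infty$ is homotopic to $\xi|U_\infty$.
\endproof

\proof[Proof of Theorem~\ref{thm-relative}]
Apply Proposition~\ref{prop-absorb} once more, with $U=M$, $S=S_\infty$,
$K=\emptyset$, and the foliation $\F_\infty$ of Lemma~\ref{lem-limit}. We
obtain a diffeomorphism $\Phi$ of $U_\infty$, and a $C^r$-foliation $\F$ of $M$
with $T\F$ homotopic to $\xi$. Its leaves are the images under $\Phi$ of the
leaves of $\F_\infty$, together with the tori of $\cZ$ on $S_\infty$. Set
$V=\Phi(\Psi_0(U_0))$. Then $M\sm V$ is a union of smoothly embedded torus
leaves, so $V$ is saturated, and $\Phi\circ\Psi_0$ is a diffeomorphism from
$(U_0,\F_0)$ to $(V,\F|V)$.
\endproof

\end{document}
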